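\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,tikz-cd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\hq}{/\!\!/}
\newcommand{\ul}{\underline}

\title[A Madsen--Weiss theorem for transformation groups]{A Madsen--Weiss theorem for compact transformation groups and stratified spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

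\begin{document}

\begin{abstract}
Let $G$ be a compact Lie group. We determine the stable homology of the moduli space of a $G$-manifold whose orbit strata have even dimension at least four, with no gap hypothesis or connectivity condition. When the strata have dimension at least six and virtually polycyclic fundamental groups, the answer holds in a linear range of degrees. The same is true for smoothly stratified spaces. For finite $G$ the answer can differ from the infinite loop space of Galatius and Sz\H ucs, and we compute the difference for cyclic branched covers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a compact Lie group and $M$ a closed smooth $G$-manifold. The orbit space $M/G$ is a finite union of connected smooth manifolds, its \emph{strata}, along each of which the isotropy type and the slice representation are constant. When the strata have even dimension we attach three invariants to $M$: an isovariant Postnikov stage $\Theta_M$, a spectrum $MT\Theta_M$, and a genus $g(M)$. The spectrum has a finite filtration whose quotients are ordinary Madsen--Tillmann spectra, one for each stratum. The genus counts handles $S^n\times S^n$ in the strata.

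Our main result expresses the homology of the moduli space $B\Diff^G(M)$ in these terms.

\begin{thm}\label{main}
Suppose that every stratum of $M/G$ has even dimension at least $6$ and virtually polycyclic fundamental group. There is a constant $c$, depending only on these groups, and a map
\[
B\Diff^G(M)\longrightarrow \big(\Omega^\infty MT\Theta_M\big)\hq\Aut(\Theta_M)
\]
which induces an isomorphism onto the homology of the path component it hits in degrees at most $(g(M)-c)/3$, for every local coefficient system on that component.
\end{thm}

Nothing is assumed about the codimensions of the strata or the way they are linked. The genus of any such $M$ can be made arbitrarily large by adding handles near finitely many orbits, without changing $\Theta_M$ (Proposition~\ref{handles}). The theorem also holds relative to a boundary. In the limit we can allow dimension four and arbitrary fundamental groups.

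\begin{thm}\label{stable}
Let $W$ be a compact $G$-manifold such that every stratum of $W/G$ has even dimension at least $4$ and meets the boundary. Let $W(g)$ be obtained by adding $g$ handles to each stratum in a collar. Then the map
\[
\colim_g B\Diff^G_\partial(W(g))\longrightarrow \big(\Omega^\infty MT\Theta_W\big)\hq\Aut_\partial(\Theta_W)
\]
is acyclic onto a path component.
\end{thm}

In Section~\ref{sec:strat} we prove both theorems for smoothly stratified spaces in place of $G$-manifolds. We do not treat strata of odd dimension, or of dimension $0$ or $2$. If these form a closed subset, as isolated fixed points do, the relative results apply to the complement of a neighbourhood of it.

For $G=1$ the theorems are the higher-dimensional analogues of the Madsen--Weiss theorem \cite{MW} proved by Galatius and Randal-Williams \cite{GRW14,GRW17,GRW18} and extended by Friedrich \cite{Fri}. We use these as input. For finite $G$, Galatius and Sz\H ucs \cite{GS} identified the loop space of the equivariant cobordism category with a fixed point space $(\Omega^\infty MT\Xi)^G$, where $\Xi$ is an equivariant tangential structure. They asked whether this space computes the homology of moduli spaces in a range, and whether its rational cohomology is at least detected on bundles. Elis \cite{Elis} answered the first question positively for finite groups under connectivity conditions, by combining isotropy separation with the non-equivariant theorems. Our induction over the strata follows that idea. What we add is a wider class of structures, with associated spectra, in which a structure with the required connectivity always exists and is canonical.

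The wider class is needed because a small sphere linking the fixed set bounds a disc in $M$, but may be essential in the free part. An equivariant tangential structure cannot record this, and it affects the stable homology. For the simplest cyclic branched covers we find infinitely many stable characteristic classes of odd degree, the first in degree one. At the same time, all Miller--Morita--Mumford classes of the fixed set built from Pontryagin classes vanish stably (Theorem~\ref{branched}).

Our structures are presheaves on a category of local models, a device due to Ayala, Francis and Tanaka \cite{AFT}; see \cite{Yea} for a related description of isovariant homotopy types. Surgery one stratum at a time goes back to Browder and Quinn \cite{BQ}, and $\Theta_M$ is modelled on Kreck's normal type \cite{Kre}.

Section~\ref{sec:defs} reduces the two theorems to four propositions, which are proved in Sections~\ref{sec:sep}--\ref{sec:handles}. Section~\ref{sec:ex} contains applications. In Section~\ref{sec:GS} we compare our spectrum with that of \cite{GS}, and answer the second question for unoriented and for almost complex manifolds, for all finite groups and in all dimensions.

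\section{Definitions}\label{sec:defs}

We work in $\infty$-categories. Colimits, fibres and balanced products of spaces, presheaves and spectra are homotopical, and $\hq$ denotes homotopy orbits. Fix $G$ and a dimension $d$.

\subsection{Tubes and strata}

A \emph{tube} is a $d$-dimensional $G$-manifold $G\times_H V$, where $V$ is an orthogonal representation of a closed subgroup $H$. An isomorphism class of tubes is called a \emph{type}. For each type $\alpha$ choose a representative
\[
T_\alpha=\R^{d_\alpha}\times Y_\alpha,\qquad Y_\alpha=G\times_H N,\qquad N^H=0.
\]
Let $A_\alpha$ be the group of equivariant automorphisms of the Euclidean vector bundle $Y_\alpha\to G/H$, which are allowed to move the base, and put $K_\alpha=O(d_\alpha)\times A_\alpha$.

By the slice theorem every orbit of a $G$-manifold $M$ has a type. We only consider manifolds with finitely many types. The orbits of type $\alpha$ form a $d_\alpha$-manifold $M_\alpha\subset M/G$, which carries a principal $A_\alpha$-bundle $Q_\alpha$. Let $\Fr_\alpha(M)$ be the fibre product of $Q_\alpha$ with the frame bundle of $M_\alpha$. If a type $\beta\ne\alpha$ occurs in $T_\alpha$, then $d_\beta>d_\alpha$.

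We use three standard facts, cf.\ \cite[Chapter VI]{Bre}.
\begin{enumerate}
\item[(F1)] The derivative along the central orbit is a weak equivalence $\Emb^G(T_\alpha,M)\simeq\Fr_\alpha(M)$. In particular $\Emb^G(T_\alpha,T_\alpha)\simeq K_\alpha$.
\item[(F2)] If $M_\alpha$ is closed in $M/G$, its preimage has a tubular neighbourhood $Q_\alpha\times_{A_\alpha}Y_\alpha\to M$. For compact $M$ the space of these is weakly contractible, also relative to a collar of the boundary.
\item[(F3)] Equivariant collars exist, and parametrized isotopy extension holds.
\end{enumerate}

\subsection{Isovariant structures}

\begin{defn}
A \emph{structure} is a presheaf of spaces $\Theta$ on the $\infty$-category of tubes and equivariant open embeddings, which is non-empty on only finitely many types. A $G$-manifold defines a structure $\ul M=\Emb^G(-,\operatorname{int}M)$. A \emph{$\Theta$-structure} on $M$ is a map $\ell\colon\ul M\to\Theta$.
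\end{defn}

Put $B_\alpha=\Theta(T_\alpha)\hq K_\alpha$ and let $\theta_\alpha\colon B_\alpha\to BO(d_\alpha)$ be the projection. By (F1), a $\Theta$-structure on $M$ gives an ordinary $\theta_\alpha$-structure on each $M_\alpha$. The restriction maps of the presheaf record how these are related along the links.

Call $\alpha$ \emph{deepest} for $\Theta$ if $\Theta(T_\alpha)\neq\varnothing$ and $\alpha$ occurs in no other tube on which $\Theta$ is non-empty. A non-empty $\Theta$ has such a type: take $d_\alpha$ minimal. We then write $\Theta'\subset\Theta$ for the subpresheaf which is empty on $T_\alpha$ and agrees with $\Theta$ otherwise. Likewise $M'\subset M$ is the complement of the orbits of type $\alpha$, so that $(\ul M)'=\ul{M'}$.

\begin{defn}
A structure is \emph{even} if it is non-empty only on types with $d_\alpha=2n_\alpha\geq4$. A map $\Phi\to\Theta$ of even structures is \emph{full} if each $\Phi(T_\alpha)\to\Theta(T_\alpha)$ is $n_\alpha$-connected. An even structure is \emph{truncated} if the fibres of each restriction map
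\[
\Theta(T_\alpha)\longrightarrow\Map(\ul{T_\alpha'},\Theta)
\]
have no homotopy in degrees $\geq n_\alpha$.
\end{defn}

Thus $\ell$ is full precisely when each $M_\alpha\to B_\alpha$ is $n_\alpha$-connected.

Write $W^{2n}_{g,1}$ for $\#^g(S^n\times S^n)$ with an open disc removed. The manifold $W_{1,1}^{2n}$ is the plumbing of two copies of $S^n\times D^n$. Call a tangential structure on it \emph{trivial} if on each copy it is homotopic to a structure pulled back along an embedding in $\R^{2n}$. Such structures are admissible in the sense of \cite{GRW18}. The \emph{genus} of $(M,\ell)$ is the largest $g$ such that every component of every $M_\alpha$ contains $g$ disjoint copies of $W_{1,1}$ with trivial $\theta_\alpha$-structure.

\subsection{The spectrum $MT\Theta$}

For a locally compact metrizable $G$-space $Z$, let $\D(Z)$ be the spectrum with $k$th space $\Map_*((Z/G)^+,S^k)$. It is covariant for open embeddings and contravariant for proper maps. For compact $Z$ it has a unit, preserved by restriction. For $U\subset Z$ open and invariant, Borsuk's homotopy extension theorem gives a cofibre sequence
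\begin{equation}\label{loc}
\D(U)\to\D(Z)\to\D(Z\setminus U).
\end{equation}

\begin{defn}
For a structure $\Theta$, set $MT\Theta=\colim_{\ul T\to\Theta}\D(T)$, the colimit over tubes with a $\Theta$-structure.
\end{defn}

The functor $MT$ preserves colimits. For $G=1$ it is the usual Madsen--Tillmann spectrum, because $\D(\R^d)=S^{-d}$ as a spectrum with $O(d)$-action.

\begin{proposition}\label{duality}
\begin{enumerate}
\item For $M$ without boundary, the canonical map $MT\ul M\to\D(M)$ is an equivalence.
\item If $\alpha$ is deepest for $\Theta$, there is a natural cofibre sequence
\[
MT\Theta'\to MT\Theta\to MT\theta_\alpha.
\]
For $\Theta=\ul M$ it is the sequence $\D(M')\to\D(M)\to\D(M_\alpha)$.
\end{enumerate}
\end{proposition}

\subsection{Moduli spaces}

Let $P$ be a closed $(d-1)$-dimensional $G$-manifold with a $\Theta$-structure on $C=P\times(0,1)$. Put
\[
\NN_\Theta(P)=\coprod_W \Map_{\ul C/}(\ul W,\Theta)\hq\Diff^G_\partial(W),
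\]
where $W$ runs over the diffeomorphism classes of compact $G$-manifolds with collared boundary $P$. For even $\Theta$, let $\NN^g_\Theta(P)$ be the union of the components where the structure is full and the genus is at least $g$.

Since $\D(P\times(0,1])$ is contractible, $\D(P)\simeq\Sigma\D(C)\simeq\Sigma MT\ul C$. The unit therefore gives a point $[P]\in\Omega^{\infty-1}MT\Theta$. Let $\Omega_PMT\Theta$ be the space of paths from the base point to $[P]$. If it is non-empty, it is a torsor for $\Omega^\infty MT\Theta$. In the cofibre sequence
\[
\D(W)\to\D(P)\to\Sigma\D(\operatorname{int}W)\simeq\Sigma MT\ul W
\]
the unit of $\D(P)$ lifts to the unit of $\D(W)$. This provides a path to $[P]$, naturally in $(W,\ell)$, and defines the \emph{Pontryagin--Thom map}
\[
\tau\colon\NN_\Theta(P)\to\Omega_PMT\Theta.
\]
In the same way a cobordism from $P$ to $P_1$ gives a path from $[P]$ to $[P_1]$. Gluing corresponds to concatenation, since restriction preserves units. For $G=1$, Atiyah duality identifies $\tau$ with the usual map.

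We write $\Aut_\partial(\Theta)$ for the automorphisms of $\Theta$ under $\ul C$. The map $\tau$ is equivariant for this group. In Theorem~\ref{stable}, $\Omega^\infty MT\Theta_W$ stands for the torsor with this action.

\subsection{The non-equivariant theorems}

For $0\le r\le\infty$, call a map \emph{$r$-acyclic} if each of its fibres is empty or has the integral homology of a point in degrees $\le r$. Such a map is injective on $\pi_0$. In degrees $\leq r$ it induces an isomorphism onto the homology of the components it hits, with any local coefficients.

These maps are closed under products, base change, filtered colimits and homotopy orbits, and, by the Serre spectral sequence, under composition. For a map over a base space, the condition can be checked on fibres.

\begin{thm}[Galatius--Randal-Williams, Friedrich]\label{input}
Let $\theta\colon B\to BO(2n)$ with $B$ path connected.
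\begin{enumerate}
\item If $2n\ge6$ and $\pi_1B$ is virtually polycyclic, there is a constant $c$ depending only on $\pi_1B$ such that $\NN^g_\theta(P)\to\Omega_PMT\theta$ is $r$-acyclic for $g\ge 3r+c$.
\item Let $2n\geq4$, and let $K=(P\times[0,1])\#(S^n\times S^n)$ be a $\theta$-cobordism from $P$ to $P$ whose structure is trivial on $W_{1,1}$. Then $\NN^0_\theta(P)\to\Omega_PMT\theta$ becomes $\infty$-acyclic on the telescopes of gluing $K$.
\end{enumerate}
\end{thm}

Part (2) is \cite[Theorem 1.5]{GRW17}. For $P\ne\varnothing$, part (1) is that theorem combined with homological stability for abelian coefficient systems, including degree zero. Stability is proved in \cite[\S7]{GRW18} for simply connected manifolds and in \cite{Fri} in general.

The case $P=\varnothing$ follows by the usual resolution by discs. The space $\NN^g_\theta(\varnothing)$ is the realization of the semi-simplicial space $p\mapsto\NN^g_\theta(\coprod_{p+1}S^{2n-1})$. All its terms map $r$-acyclically onto the same components of $\Omega^\infty MT\theta$, and hence so does the realization.

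If $B$ has finitely many components, we apply the theorem to each of them and take the product.

\subsection{Proof of the main theorems}

We need three more propositions.

\begin{proposition}\label{cutting}
Let $\alpha$ be deepest for $\Theta$ and let $W\in\NN_\Theta(P)$. Let $W^\circ$ be the complement of an open tubular neighbourhood of the orbits of type $\alpha$, with corners rounded, and put $P^\circ=\partial W^\circ$. There is a map of fibre sequences
\[
\begin{tikzcd}
\NN_{\Theta'}(P^\circ)\rar\dar{\tau}&\NN_\Theta(P)\rar\dar{\tau}&\NN_{\theta_\alpha}(P_\alpha)\dar{\tau}\\
\Omega_{P^\circ}MT\Theta'\rar&\Omega_PMT\Theta\rar&\Omega_{P_\alpha}MT\theta_\alpha,
\end{tikzcd}
\]
with fibres taken over $W_\alpha$. For even $\Theta$ the same holds with $\NN^g$ in place of $\NN$.
\end{proposition}

\begin{proposition}\label{postnikov}
Every even structure admits a full map to a truncated one. If $\Phi\to\Psi$ is full and $\Theta$ is truncated, then $\Map(\Psi,\Theta)\to\Map(\Phi,\Theta)$ is an equivalence.
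\end{proposition}

For even $\ul W$ there is thus an essentially unique full map $\ul W\to\Theta_W$ with truncated target. This defines $\Theta_W$, and $g(W)$ is the genus for this structure.

\begin{proposition}\label{handles}
Suppose $\ul{T_\alpha}$ is even. There is a $G$-manifold $T_\alpha^\#$, equal to $T_\alpha$ outside a compact set and with $\alpha$-stratum $\R^{2n_\alpha}\#(S^{n_\alpha}\times S^{n_\alpha})$, with the following property. Let $\Theta$ be truncated, let $\ell$ be a $\Theta$-structure on $W$, and let $W^\#$ be obtained by replacing a tube $T_\alpha\subset W$ by $T^\#_\alpha$. Then $W^\#$ has a $\Theta$-structure, natural in $(\Theta,\ell)$, which agrees with $\ell$ outside the compact set, is trivial on the new copy of $W_{1,1}$, and is full if $\ell$ is.
\end{proposition}

We call this \emph{adding a handle}. If the tube is small, it raises the genus of one stratum and lowers that of none.

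\begin{thm}\label{structured}
Let $\Theta$ be even, with all $d_\alpha\geq6$. Suppose each $B_\alpha$ has finitely many components, all with virtually polycyclic fundamental group. Let $c$ be the largest of the corresponding constants in Theorem~\ref{input}. Then $\tau\colon\NN^g_\Theta(P)\to\Omega_PMT\Theta$ is $r$-acyclic for $g\ge3r+c$.
\end{thm}

\begin{proof}
Induct on the number of types, for all $P$ at once. If $\Theta$ is empty, both sides are points. Otherwise choose a deepest $\alpha$ and factor $\tau$ as
\begin{equation}\label{factor}
\NN^g_\Theta(P)\to\NN^g_{\theta_\alpha}(P_\alpha)\times_{\Omega_{P_\alpha}MT\theta_\alpha}\Omega_PMT\Theta\to\Omega_PMT\Theta.
\end{equation}
The second map is a base change of an $r$-acyclic map. Over a point of $\NN^g_{\theta_\alpha}(P_\alpha)$, the first map either has empty source or is the map $\tau$ for $\Theta'$, by Proposition~\ref{cutting}. It is $r$-acyclic by induction.
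\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We treat a compact $W$ with possibly empty boundary $P$. Put $\Theta=\Theta_W$. By Proposition~\ref{postnikov}, $\Map(\ul W,\Theta)\simeq\Map(\Theta,\Theta)$. An endomorphism corresponding to a full map induces an equivalence on maps into every truncated structure, so it is invertible. Hence the full structures extending the given one on the collar form a torsor for $\Aut_\partial(\Theta)$. The same applies to any other manifold with a full $\Theta$-structure, so
\begin{equation}\label{unstr}
\NN^g_\Theta(P)\hq\Aut_\partial(\Theta)\simeq\coprod_X B\Diff^G_\partial(X),
\end{equation}
where $X$ runs over the manifolds occurring in $\NN^g_\Theta(P)$. By fullness, $B_\alpha$ and $W_\alpha$ have the same components and fundamental groups. Now take $g=g(W)$ and pass to homotopy orbits in Theorem~\ref{structured}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{stable}]
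Put $\Theta=\Theta_W$ and $P=\partial W$. For each stratum $b$ choose an orbit of $P$ in $b$, and choose disjoint closed tubes in $P$ around these orbits. Let $K_b$ be obtained from $P\times[0,1]$ by adding a handle over the tube belonging to $b$. The supports are disjoint, so gluing the $K_b$ defines commuting $\Aut_\partial(\Theta)$-equivariant self-maps of $\NN^0_\Theta(P)$. They cover self-equivalences of $\Omega_PMT\Theta$.

We show by induction on the number of types that $\tau$ is $\infty$-acyclic on the telescope of all these maps. In \eqref{factor}, with $g=0$, first form the telescope of the $K_b$ not of type $\alpha$. These are supported away from a tubular neighbourhood of the $\alpha$-stratum. By Proposition~\ref{cutting} and induction, the first map becomes $\infty$-acyclic. It remains so on the telescope of the remaining $K_b$, where the second map becomes $\infty$-acyclic by Theorem~\ref{input}(2). Conclude using \eqref{unstr}.
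\end{proof}

\section{Isotropy separation}\label{sec:sep}

\subsection{Spectra}

Call a functor on $G$-manifolds without boundary and open embeddings \emph{local} if it sends $\varnothing$ to an initial object, unions of two invariant open sets to pushouts, and increasing unions to colimits. The functor $M\mapsto\ul M$ is local by (F1). The functor $\D$ is local by \eqref{loc}, and because maps vanishing at infinity can be deformed to have compact support.

\begin{lemma}\label{local}
A natural transformation of local functors which is an equivalence on tubes is an equivalence.
\end{lemma}

\begin{proof}
First let $\nu=Q\times_{A_\alpha}Y_\alpha$ be a bundle over a $d_\alpha$-manifold $F$, and consider $\nu|_O$ for open $O\subset F$. The transformation is an equivalence when $O$ is convex in a chart. By locality it is one for finite unions of such sets in one chart, then for all open subsets of a chart, and then for $O=F$.

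For general $M$, take a deepest $\alpha$ and a tubular neighbourhood $\nu$. Then $M=M'\cup\nu$ and $M'\cap\nu=\nu'$. Since $M'$ and $\nu'$ have fewer types, induction finishes the proof.
\end{proof}

For $\alpha$ deepest for $\Theta$, consider the square
\begin{equation}\label{pushout}
\begin{tikzcd}
\Theta(T_\alpha)\times_{K_\alpha}\ul{T'_\alpha}\rar\dar&\Theta(T_\alpha)\times_{K_\alpha}\ul{T_\alpha}\dar\\
\Theta'\rar&\Theta.
\end{tikzcd}
\end{equation}
On $T_\alpha$ both vertical maps are equivalences, and on every other tube both horizontal maps are. So the square is a pushout. For $\Theta=\ul\nu$, the first paragraph of the preceding proof shows that the right vertical map is an equivalence. Hence, for every structure $\Theta$,
\begin{equation}\label{tube}
\Map(\ul\nu,\Theta)\simeq\Map_{K_\alpha}(\Fr_\alpha(\nu),\Theta(T_\alpha)).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{duality}]
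Part (1) holds on tubes by definition, and in general by Lemma~\ref{local}.

For (2), apply $MT$ to \eqref{pushout}. By (1) and \eqref{loc}, the cofibre of $MT\ul{T'_\alpha}\to MT\ul{T_\alpha}$ is $\D(\R^{d_\alpha})=S^{-d_\alpha}$, on which $K_\alpha$ acts through $O(d_\alpha)$. So the cofibre of $MT\Theta'\to MT\Theta$ is
\[
\Theta(T_\alpha)_+\wedge_{K_\alpha}S^{-d_\alpha}=MT\theta_\alpha.
\]
The last assertion follows from the naturality of \eqref{loc} for embeddings $T_\alpha\to M$.
\end{proof}

\subsection{Moduli spaces}

\begin{proof}[Proof of Proposition~\ref{cutting}]
As $\alpha$ is deepest, $X_\alpha$ is compact for each $X\in\NN_\Theta(P)$. The top right map is $X\mapsto X_\alpha$.

A $\theta_\alpha$-structure on a manifold $F$ is the same as a principal $A_\alpha$-bundle $Q$ together with a $K_\alpha$-map $\Fr(F)\times_FQ\to\Theta(T_\alpha)$. By \eqref{tube}, this map amounts to a $\Theta$-structure on $Q\times_{A_\alpha}Y_\alpha$. Let $\nu$ be the closed tubular neighbourhood in $W$. By (F2), the fibre over $W_\alpha$ is then the moduli space of $\Theta$-manifolds $X$ equipped with an embedding of the $\Theta$-manifold $\nu$ which is standard on the collar and covers all orbits of type $\alpha$.

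By (F3), passing to the complement of $\nu$ identifies the underlying moduli space with that of manifolds having boundary $P^\circ$ and no orbits of type $\alpha$. By locality of $X\mapsto\ul X$, extending the structure from $\nu$ and the collar to $X$ is the same as extending it from $P^\circ$ to the complement. So the top row is a fibre sequence, and its first map glues on a fixed cobordism from $P^\circ$ to $P$.

The right square commutes by Proposition~\ref{duality}(2), since $\D(X)\to\D(X_\alpha)$ preserves units. This square is natural for maps of structures and for gluing cobordisms. Applying naturality to $\Theta'\to\Theta$ and the fixed cobordism gives the map of fibres. The resulting map from $\Omega_{P^\circ}MT\Theta'$ to the fibre of the bottom right map is a map of torsors for $\Omega^\infty MT\Theta'$, hence an equivalence.

Finally, for $\beta\neq\alpha$ the inclusion of the interior of $X^\circ_\beta$ in that of $X_\beta$ is isotopic to a diffeomorphism. Thus $X$ is full of genus at least $g$ exactly when $X^\circ$ and $X_\alpha$ are.
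\end{proof}

\section{Postnikov stages}

\begin{proof}[Proof of Proposition~\ref{postnikov}]
Both statements are proved by induction on the number of types. Let $\alpha$ be deepest for $\Phi$.

For existence, choose a full map $\Phi'\to\Lambda$ with $\Lambda$ truncated. Take the $K_\alpha$-equivariant Moore--Postnikov factorization
\[
\Phi(T_\alpha)\to Z\to\Map(\ul{T'_\alpha},\Lambda),
\]
in which the first map is $n_\alpha$-connected and the fibres of the second have no homotopy in degrees $\ge n_\alpha$. Define $\Theta$ as the pushout of
\[
\Lambda\longleftarrow Z\times_{K_\alpha}\ul{T'_\alpha}\longrightarrow Z\times_{K_\alpha}\ul{T_\alpha}.
\]
Then $\Theta'=\Lambda$ and $\Theta(T_\alpha)=Z$, so $\Theta$ is truncated. The square \eqref{pushout} for $\Phi$ gives a full map $\Phi\to\Theta$.

Now let $\Phi\to\Psi$ be full and $\Theta$ any truncated structure. The structures $\Phi$ and $\Psi$ are non-empty on the same types, and $\Map(\Psi',\Theta)\simeq\Map(\Phi',\Theta)$ by induction. By \eqref{pushout}, a fibre of $\Map(\Psi,\Theta)\to\Map(\Psi',\Theta)$ is the space of $K_\alpha$-equivariant lifts of a map $\Psi(T_\alpha)\to\Map(\ul{T'_\alpha},\Theta)$ to $\Theta(T_\alpha)$. The same holds for $\Phi$. These spaces of lifts agree by obstruction theory, because $\Phi(T_\alpha)\to\Psi(T_\alpha)$ is $n_\alpha$-connected and $\Theta$ is truncated.
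\end{proof}

The construction starts at the principal stratum. The structure on a singular stratum then remembers, along with its tangent and normal bundles, how its links map to the structures already built.

\section{Adding handles}\label{sec:handles}

A trivial surgery on the $\alpha$-stratum creates a handle there. It also creates homotopy below the middle dimension in the neighbouring strata, which must be removed.

\begin{proof}[Proof of Proposition~\ref{handles}]
For a $(d+1)$-dimensional structure $\Phi$ put $\sigma\Phi(T)=\Phi(T\times\R)$, and write $W^{\mathrm{st}}=\sigma(\ul{W\times\R})$. By (F1), on $T_\beta$ the map $\ul W\to W^{\mathrm{st}}$ has the connectivity of $O(2n_\beta)\to O(2n_\beta+1)$. So it is full.

By Proposition~\ref{postnikov}, $\ell$ extends uniquely over $W^{\mathrm{st}}$, and the extension is full if $\ell$ is. It therefore suffices to construct a full map $\ul{W^\#}\to W^{\mathrm{st}}$ which is standard outside the tube and trivial on the new handle. We obtain it from a cobordism.

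A \emph{$j$-handle of type $\beta$} is $D^j\times D^{2n_\beta+1-j}\times D(Y_\beta)$. Attaching one changes the presheaf of a cobordism by attaching a cell $D^j\times\ul{T_\beta\times\R}$, by locality and \eqref{tube}. It affects only the stratum of type $\beta$ and strata of larger dimension. Seen from the outgoing boundary, it is attached along
\[
D^j\times\partial\big(D^{2n_\beta+1-j}\times D(Y_\beta)\big).
\]
From that side it adds a cell of dimension $2n_\beta+1-j$ to the $\beta$-stratum. On every other stratum it deformation retracts radially to the attaching region. Hence:
\begin{itemize}
\item[$(*)$] If all handles of a cobordism $N$ of each type $\beta$ have index at most $n_\beta$, then each pair $(N_\beta,\partial_1N_\beta)$ is $n_\beta$-connected. Here $\partial_1N$ is the outgoing boundary.
\end{itemize}

Put $T=T_\alpha$ and $n=n_\alpha$. Start with $T\times[0,1]$ and attach one standard unknotted $n$-handle of type $\alpha$ inside $T\times\R$. The result $N$ comes with a retraction $\rho\colon\ul N\to\ul{T\times\R}$, which is $n$-connected on type $\alpha$. The $\alpha$-stratum of $\partial_1N$ is the standard $\R^{2n}\#(S^n\times S^n)\subset\R^{2n+1}$. Each of its two core spheres bounds a disc in $\R^{2n+1}$ over which its normal framing extends. So the induced structure on $W_{1,1}$ is trivial.

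Now treat the types $\beta\neq\alpha$ in order of increasing dimension. Suppose $\rho$ is $j$-connected on type $\beta$, with $j<n_\beta$, and take a class in the relative $\pi_{j+1}$. Its boundary is a map $S^j\to\Fr_\beta(N)$. By $(*)$ and general position, this can be moved to cover an embedding in $\partial_1N_\beta$. Since $O(2n_\beta+1)/O(2n_\beta-j)$ is $j$-connected, the framing can be moved to that of the attaching map of a $(j+1)$-handle of type $\beta$. Attach this handle, and extend $\rho$ using the given nullhomotopy.

All strata have the homotopy type of finite complexes. So finitely many steps make $\rho$ $n_\beta$-connected on type $\beta$, as in \cite[Theorem 1.2]{Wall}. Earlier types are unchanged. At the end put $T^\#=\partial_1N$.

Attach the same handles to $W\times[0,1]$ to obtain $N_W$. By locality $\ul{N_W}$ is the pushout of $\ul{W\times\R}$ and $\ul N$ along $\ul{T\times\R}$. So $\rho$ induces a retraction $\ul{N_W}\to\ul{W\times\R}$ with the same connectivity. In
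\[
\ul{W^\#}\to(W^\#)^{\mathrm{st}}\to\sigma\ul{N_W}\to W^{\mathrm{st}}
\]
the first and last maps are full, and the middle one is full by $(*)$. The composite is the required map.
\end{proof}

\section{Stratified spaces}\label{sec:strat}

A \emph{smoothly stratified space} $X$ is obtained from a manifold with corners $\widetilde X$, equipped with an iterated fibration structure, by collapsing the compact fibres of the boundary fibrations \cite[\S2]{ALMP}. Compact Whitney stratified sets are of this form. Complex projective varieties give examples in which all strata have even dimension. By an embedding or a diffeomorphism we mean one of the resolutions $\widetilde X$ which carries fibres onto fibres.

Take as tubes the spaces $\R^k\times C(L)$, where $C(L)$ is the open cone on a compact stratified space $L$. Put $Y_\alpha=C(L)$ and $A_\alpha=\Diff(L)$. Let $D(Y_\alpha)$ be the closed cone and $Q_\alpha$ the principal bundle associated to the bundle of links. The definitions of Section~\ref{sec:defs} then apply with $G$ trivial.

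\begin{thm}
Theorems~\ref{main}, \ref{stable} and \ref{structured} hold for compact smoothly stratified spaces.
\end{thm}

\begin{proof}
The proofs used only the conical form of the tubes and the facts (F1)--(F3), so we verify these facts.

Call a function on $\widetilde X$ \emph{basic} if it is constant on the fibres. Call a vector field basic if it is tangent to the faces and projectable along their fibrations. In a tube, the Euclidean and cone coordinates are basic, and away from the cone point so are the basic functions on $L$. By induction on the depth there are basic partitions of unity. Basic vector fields can therefore be patched, and their flows preserve fibres. The usual proof of (F3) now applies.

A tubular neighbourhood of a closed stratum is a collar of the corresponding boundary hypersurface compatible with the other fibrations. Its germ is the flow of a vector field which points inwards along this hypersurface and is basic along the others. Such fields form a non-empty convex set, which gives (F2).

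For (F1), evaluation at the centre of the tube is a fibration over the stratum, by (F3). After shrinking, an embedding in its fibre is a self-embedding of $\R^k\times[0,\infty)\times\widetilde L$ preserving the central fibre. Conjugating by dilations of the first two factors deforms it to a map
\[
(x,t,l)\mapsto(Ax+t\,v(l),\ t\,u(l),\ \lambda(l)).
\]
Here $A\in GL_k(\R)$, $\lambda\in\Diff(L)$, and $v$ and $u>0$ are basic functions. The choices of $(v,u)$ form a convex set, so the fibre is equivalent to $O(k)\times\Diff(L)$.
\end{proof}

\section{Examples and applications}\label{sec:ex}

\subsection{Classification and stability}

In degree zero, Theorem~\ref{structured} gives an equivariant form of Kreck's classification theorem \cite{Kre}.

\begin{coro}
Let $M_0$ and $M_1$ be as in Theorem~\ref{main}, both of genus at least $c$. They are equivariantly diffeomorphic if and only if some equivalence $\Theta_{M_0}\simeq\Theta_{M_1}$ matches their classes in $\pi_0MT\Theta_{M_i}$.\qed
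\end{coro}

Adding a handle in a collar covers a self-equivalence of the target of $\tau$. The relative form of Theorem~\ref{main} therefore gives homological stability.

\begin{coro}
Let $W$ be compact, with strata as in Theorem~\ref{main}. Adding a handle in a collar induces an isomorphism on $H_i(B\Diff^G_\partial(-);\Z)$ for $i\le(g(W)-c)/3$.\qed
\end{coro}

\subsection{Cyclic branched covers}

Let $n\ge4$, $m=n-1$ and $G=\Z/q$ with $q\geq2$. Embed $F=W^{2m}_{g,1}$ in $D^{2n-1}\subset D^{2n}$ by adding $g$ standard handles to the equatorial disc. Form the boundary connected sum of $D^{2n}$ with $W^{2n}_{g,1}$ away from $F$. Let $X_g$ be the $q$-fold cyclic cover of the result, branched along $F$. Put
\[
R=\Q[e,\ p_i:\ n/4<i<n],\qquad |e|=2n,\quad |p_i|=4i.
\]

\begin{thm}\label{branched}
In degrees at most $(g-c)/3$, the ring $H^*(B\Diff^G_\partial(X_g);\Q)$ is free graded-commutative on the following classes:
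\begin{enumerate}
\item a class $\kappa_a$ of degree $|a|-2n$, for each monomial $a\in R$ with $|a|>2n$;
\item a class $\kappa^F_{\epsilon p}$ of degree $|p|$, for each monomial $p\ne1$ in the $p_i$, where $\epsilon$ is the Euler class of $F$;
\item a class $\lambda_a$ of odd degree $|a|+1$, for each monomial $a\in R$, including $a=1$.
\end{enumerate}
The Miller--Morita--Mumford classes $\kappa^F_p$ of the fixed set vanish in this range.
\end{thm}

\begin{proof}
Let $V=\R^{2m}\oplus\C$, with $G$ rotating $\C$. Then $\partial X_g=S(V)$. There are two types, free and fixed, which we label $0$ and $1$.

\emph{The structure.} The complement $D^{2n}\setminus F$ is equivalent to the unreduced suspension of $D^{2n-1}\setminus F$, and the latter is equivalent to two disjoint wedges of $m$-spheres. So the free stratum $E$ is equivalent to $S^1\vee\bigvee S^n$.

Extend the Euclidean framing of $D^{2n}$ over $W^{2n}_{g,1}$, trivially on each handle. Frame $F$ so that the sum with its normal framing is homotopic to the ambient framing. This is possible because $\pi_mO(2m)\cong\pi_mO(2n)$. The handles of $F$ are then trivial, as in Section~\ref{sec:handles}. These framings and the linking map $E\to\C^\times/G$ are compatible on the link of $F$. By \eqref{pushout} they define a map $\ul{X_g}\to\ul V$.

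This map is full, and so is its restriction to the collar. Hence $\Theta=\Theta_{X_g}$ equals $\Theta_V$, the group $\Aut_\partial(\Theta)$ is contractible, and $g(X_g)\ge g$. By the relative form of Theorem~\ref{main}, the ring in question is free on $H^{>0}(MT\Theta;\Q)$ in the stated range.

\emph{The layers.} Write $\langle n\rangle$ for the $n$-connected cover. Factoring $S^1\to BO(2n)\times BG$ gives $B_0=S^1\times BO(2n)\langle n\rangle$.

The space $\Lambda=\Map(\ul{V'},\Theta)$ consists of sections of a fibration over $S^1$ with fibre $S^1\times\tau_{\le m}O(2n)$. So it has no homotopy above degree $m$. By construction, $B_1$ is the $m$-connected cover of $\Lambda\hq K_1$. The boundary map $\pi_{m+1}BK_1\to\pi_m\Lambda$ is injective, since after evaluation at a point of $S^1$ it is the stabilization $\pi_mO(2m)\to\pi_mO(2n)$. As $A_1$ is $U(1)$ or $O(2)$, we conclude that $B_1=BO(2m)\langle n\rangle$.

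\emph{The extension.} Let $x$ generate $H^1(S^1)$. Up to Thom shifts,
\[
H^*(MT\theta_0)=R\oplus xR,\qquad H^*(MT\theta_1)=\Q[\epsilon,\ p_i:\ n/4<i<m].
\]
By \eqref{pushout}, the connecting homomorphism of Proposition~\ref{duality}(2) is pullback to the link bundle $B_1\times S^1$, followed by the connecting homomorphism of $\D(\C^\times/G)\to\D(\C/G)\to\D(0)$. The latter is integration over the circle.

So the connecting homomorphism vanishes on $R$ and sends $xa$ to $\pm\bar a$, where $\bar e=0$, $\bar p_m=\epsilon^2$ and $\bar p_i=p_i$ for $i<m$. Its kernel is $R\oplus xeR$, which gives (1) and (3). Its image is spanned by the Pontryagin monomials, which gives (2) and the vanishing statement.
\end{proof}

\section{Relationship to the equivariant cobordism category}\label{sec:GS}

Let $G$ be finite and let $\Xi$ be a $(GL_d(\R)\times G)$-space. Following \cite{GS}, let $B$ be the associated $G$-space, $\gamma$ its $d$-dimensional $G$-vector bundle, and $MT\Xi=B^{-\gamma}$ the genuine Thom $G$-spectrum. Their theorem identifies $(\Omega^\infty MT\Xi)^G$ with the loop space of the classifying space of the cobordism category of $G$-manifolds with $\Xi$-structure.

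\subsection{Comparison of spectra}

Define a structure by $\Theta_\Xi(T)=\Map_{GL_d\times G}(\Fr(T),\Xi)$. By Lemma~\ref{local}, applied with values in the opposite of the category of spaces, $\Theta_\Xi$-structures are the same as equivariant $\Xi$-structures.

\begin{proposition}
There is an equivalence $MT\Theta_\Xi\simeq(MT\Xi)^G$, under which $\tau$ is the equivariant Pontryagin--Thom map.
\end{proposition}

\begin{proof}
For a tube with $\Xi$-structure, inflation and equivariant Atiyah duality \cite[III.5]{LMS} give natural maps
\[
\D(T)\to F(T^+,\mathbb S_G)^G\simeq\mathrm{Th}(-\gamma|_T)^G\to(MT\Xi)^G.
\]
Their colimit is the comparison map. The same formula applies to a closed manifold, and sends its unit to its collapse class.

For a family $\mathcal F$ of subgroups, let $\Theta_{\mathcal F}\subset\Theta_\Xi$ be the part supported on tubes with isotropy in $\mathcal F$. The comparison map refines to maps $MT\Theta_{\mathcal F}\to(E\mathcal F_+\wedge MT\Xi)^G$. Consider two families differing by the conjugacy class of $H$, with Weyl group $WH$. The cofibre on the left is $\bigvee_\alpha MT\theta_\alpha$, over the types with isotropy $H$. The cofibre on the right is $(\Phi^HMT\Xi)_{hWH}$, which is the Thom spectrum of $-\gamma^H$ over $B^H\hq WH$ \cite[V]{LMS}.

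For such a tube $T=T_\alpha$, the induced map
\[
\D(\R^{d_\alpha})\to\big(\Phi^H\mathrm{Th}(-\gamma|_T)\big)_{hWH}\simeq S^{-d_\alpha}
\]
is a desuspension of the equivalence $\mathbb S\to(\mathbb S_H)^H\to\Phi^H\mathbb S_H$. The map of cofibres is thus the map of Thom spectra covering $\coprod_\alpha B_\alpha\to B^H\hq WH$. This is an equivalence, since both sides classify an orbit of type $G/H$ with an equivariant map to $B$. Induction over families finishes the proof.
\end{proof}

By Theorem~\ref{structured}, the map of \cite{GS} is therefore a homology isomorphism in a range whenever the $\Xi$-structure is full and the strata are as in Theorem~\ref{main}. This is the kind of statement proved in \cite{Elis}. By contrast, the classes $\lambda_a$ of Theorem~\ref{branched} do not come from any $\Xi$ for which $(MT\Xi)^G$ has rational cohomology in even degrees only.

\subsection{Detection of characteristic classes}

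By \cite[\S7.2]{GS}, the rational cohomology of a component of $(\Omega^\infty MT\Xi)^G$ is free graded-commutative on classes $\kappa_{H,a}$. On a bundle, $\kappa_{H,a}$ is the integral over the fibrewise $H$-fixed set of a $WH$-invariant twisted class $a$ on $B^H$.

\begin{thm}\label{detect}
Let $\Xi$ be a point, or $GL_{2n}(\R)/GL_n(\C)$ with trivial $G$-action. Every non-zero polynomial in the classes $\kappa_{H,a}$ is non-zero on some bundle of closed $G$-manifolds with $\Xi$-structure.
\end{thm}

The non-equivariant problem was solved by Ebert \cite{Ebe}. Since low-dimensional strata occur here, we argue directly, starting from surfaces.

\begin{lemma}\label{surfaces}
Let $Z$ be a finite complex and $0\neq a\in H^j(BU(1)^k\times Z;\Q)$, with $j\ge2k$. There is a bundle of closed $2k$-manifolds, with vertical tangent bundle a sum of $k$ complex line bundles and with a map from its total space to $Z$, on which the fibre integral of $a$ is non-zero.
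\end{lemma}

\begin{proof}
We may assume $Z$ connected. The case $k=0$ is trivial. For $k=1$ and $j=2$, use a single surface. For $k=1$ and $j>2$, the homology of $\Omega^\infty(MTSO_2\wedge Z_+)$ is a localization of the homology of the monoid of surfaces over $Z$ with one boundary circle \cite{GRW10}. So the primitive class $\kappa_a$ is non-zero on a bundle of such surfaces, which we cap off with discs.

For $k>1$, choose a non-zero term $t_1^{i_1}\cdots t_k^{i_k}\otimes z$ of $a$, numbered so that $i_1$ is largest. The coefficient of $t_2^{i_2}\cdots t_k^{i_k}$ in $a$ then has degree at least two. Detect it by a surface bundle $S\to Z_1$. Integration along $S$ turns $a$ into a non-zero class of degree $j-2$ on $BU(1)^{k-1}\times Z_1$. Detect this class by induction, and pull $S$ back to the resulting total space.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{detect}]
As in \cite{Ebe}, it suffices to detect linear combinations. Indeed, the classes are additive under disjoint union. On disjoint unions over products of $s$ bases, the component of a polynomial of length $s$ in $\widetilde H^{\otimes s}$ is the symmetrization of its leading part.

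Given a homogeneous $\sum_H\kappa_{H,a_H}\neq0$, choose $H$ minimal with $a_H\ne0$. On a bundle with fibre $G\times_HL$ the sum equals $|WH|\int_{L^H}a_H$. Choose a component of $B^H$ on which $a_H\neq0$, and let $N$ be its normal representation.

If $\Xi$ is a point, this component is $BO(l)\times B\Aut_H(N)$. Here $l$ is even, since otherwise the twisted rational cohomology vanishes. Lemma~\ref{surfaces} gives a bundle with fibre $F$, carrying an $H$-vector bundle $\nu$ of type $N$, with $\int_Fa_H\neq0$. Take $L=S(\nu\oplus\R)$, whose fixed set is two copies of $F$.

In the almost complex case the component is $BU(k)\times B\Aut_H(N)$. Fix a large $r$. For each non-trivial irreducible representation $\mu$ we need a bundle of closed complex $H$-manifolds with the following property: its fixed set consists of sections with normal bundles $\mu\otimes L_i$, and $\sum_ic_1(L_i)^j\neq0$ for $0\le j\le r$.

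If $\dim\mu>1$, use $\mathbf P(\mu\otimes\mathcal O(1)\oplus\C)$ over $\C\mathbf P^r$. If $\mu$ is a character of order $q$, use the universal bundle of $q$-fold cyclic covers of a surface of large genus, totally branched over $q$ marked points with equal local monodromy. Its equivariant mapping class group maps to the pure mapping class group with finite kernel and image of finite index. So the non-vanishing follows from the stable algebraic independence of the cotangent classes \cite{Loo}.

Take the product of these bundles over the irreducible summands of $N$, with base a finite complex $Z$. Summing over the fixed sections gives a linear map $H^*(B\Aut_H(N);\Q)\to H^*(Z;\Q)$. It is injective in degrees $\le2r$, as one sees by restricting to a maximal torus. Thus $a_H$ gives a non-zero class on $BU(1)^k\times Z$. Detect it by Lemma~\ref{surfaces} and pull the product bundle back to the total space. The result is a bundle of closed almost complex $H$-manifolds $L$ with $\int_{L^H}a_H\ne0$.
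\end{proof}

\end{document}
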